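\documentclass[11pt,letterpaper]{amsart}

\usepackage{amssymb,amsthm,amsmath}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\W}{\mathcal W}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\wind}{wind}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Counterexamples to Loewner's Conjecture]
{Smooth and Semialgebraic Counterexamples to Loewner's Index Conjecture
in Higher Orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a real function of $z=x+iy$. Loewner's conjecture asserts
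that an isolated zero of $\partial^nf/\partial\bar z^n$ has index at
most $n$. We disprove it for $C^\infty$ functions in every order
$n\ge3$: every integer is the index of such a zero (\S\ref{Results}).

For $n\ge 3$ the conjecture fails even without oscillation. Every integer
is already attained by a homogeneous semialgebraic function of class
$C^{2n-3}$. We find exactly the degrees $m>n$ for which all homogeneous
functions obey Loewner's bound: they are the integers, and the real
numbers $m\ge 2n-2$.

The case $n=3$ yields a $C^\infty$ ovaloid with only one quadratic point
(\S\ref{Quadratic}). The real analytic case of the conjecture is not
treated (\S\ref{Open}).
\end{abstract}

\maketitle

Take a real-valued function $f$, of class $C^n$ near $0\in\C$, and
write
\begin{equation*}
L:=\partial_x+i\partial_y=2\,\partial/\partial\bar z .
\end{equation*}
We regard $L^nf$ as a vector field. For $n=1$ it is the gradient of $f$.
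For $n=2$ it is $f_{xx}-f_{yy}+2if_{xy}$, the trace-free part of the Hessian.

\begin{defn}
Suppose $0$ is an isolated zero of $L^nf$. The {\it index of order $n$} of
$f$, denoted by $\ind_n(f)$, is the winding number about $0$ of the loop
\begin{equation*}
\theta\mapsto (L^nf)(re^{i\theta}),\qquad 0\le\theta\le2\pi,\quad r>0
\text{ small}.
\end{equation*}
\end{defn}

{\it Loewner's conjecture}, which dates from about 1950, is the inequality
\begin{equation}\label{loewner}
\ind_n(f)\le n .
\end{equation}
It has been studied both for real analytic and for smooth functions; see
\cite{titus}, \cite{ando}, \cite{afu}. For $n=1$ it is the classical bound
on the index of a gradient. For $n=2$ it is the local form of
Carath\'eodory's conjecture on umbilics, which in the analytic case is
the subject of \cite{hamburger} and \cite{ivanov}. An argument for
analytic functions and all $n$ was published by Titus \cite{titus}; its
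completeness has been questioned (see \cite{ivanov}). The evidence for
general $n$ is a theorem of Loewner \cite{loewner} on the winding of
closed curves, which gives \eqref{loewner} for homogeneous polynomials.

Two negative results are known to us, both for $n=2$. Ando, Fujiyama and
Umehara \cite{afu} obtained arbitrarily large indices from functions
which are only $C^1$ at the origin. A $C^\infty$ counterexample was
announced by Alp\"oge in 2026 \cite{alpoge}. It starts from an explicit
doubly periodic function whose trace-free Hessian has no zero; this is
composed with a map having a pole, and multiplied by a flat factor. We
borrow that device in Lemma \ref{damp} and in the proof of Theorem S.
An example of order $2$ does not give one of higher order, since $L$
does not preserve real functions. We know of no earlier counterexample for any
$n\ge3$.

\smallskip
We give two unrelated constructions.

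\emph{The first is smooth.} We begin with a plane wave, for which $L^nf$ is
real and vanishes on parallel lines. A perturbation of second order removes
each of these lines, and lets the vector field pass the origin on whichever side
we choose. The choices can be made independently, and so every integer
occurs as an index (Theorem S).

\smallskip
\emph{The second is semialgebraic,} and it has no counterpart among $C^2$
functions when $n=2$. For $f=r^mh(\theta)$ the index is governed by an
ordinary differential operator on the circle. We determine all the
winding numbers which such an operator can produce (Theorem W). It turns out
that \eqref{loewner} breaks down for each non-integral degree $m$ between $n$
and $2n-2$ (Theorem H). This interval is non-empty precisely when $n\ge3$.

\smallskip
The objects used in the two constructions are introduced in
\S\ref{Models}. The theorems are stated in \S\ref{Results}, and proved in
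\S\ref{Lemmas} and \S\ref{Proofs}. In \S\ref{Quadratic} we apply the
case $n=3$ to the projective analogue of Carath\'eodory's conjecture.

\smallskip
\noindent
{\bf Conventions: }
We write $\N:=\{0,1,2,\dots\}$. The letter $h$ always stands for a real
$C^\infty$ function on the circle $\R/2\pi\Z$. If $R(t)$ is a polynomial,
then $Rh$ means $R(d/d\theta)h$. The winding number about $0$ of a loop
$\gamma$ in $\C\setminus\{0\}$ is $\wind(\gamma)$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\medskip
\section{Stripes and Sturm chains.}\label{Models}
\medskip

\subsection{Stripes}\label{Stripes}
Fix $n\ge2$, and write $L^n=A+iB$, where
\begin{equation*}
A=\partial_x^n-\binom n2\partial_x^{n-2}\partial_y^2+\cdots,\qquad
B=n\,\partial_x^{n-1}\partial_y-\binom n3\partial_x^{n-3}\partial_y^3+\cdots
\end{equation*}
are real operators. On a function of the form $\varphi(x)e^{iy}$ they act as
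$a(d/dx)$ and $i\,b(d/dx)$ respectively, with
\begin{equation*}
a(t):=\tfrac12[(t+1)^n+(t-1)^n],\qquad b(t):=\tfrac12[(t+1)^n-(t-1)^n].
\end{equation*}
The polynomials $a$, $b$ are coprime, and $\deg b=n-1\ge1$. Hence $a$, $b$
and $tb$ are linearly independent. (This is false for $n=1$.)

Take a sign $\sigma=\pm1$. By this independence there is a complex
$C^\infty$ function $\varphi_\sigma$, with compact support in $(-1,1)$, such
that
\begin{equation*}
b(d/dx)\varphi_\sigma=0,\quad a(d/dx)\varphi_\sigma=1,\quad
i\,b(d/dx)\varphi_\sigma'=-2\sigma \qquad\text{at } x=0 .
\end{equation*}
Take also a real $C^\infty$ function $\chi$, with compact support in $(-1,1)$,
equal to $1$ near $0$. Put
\begin{equation*}
u_\sigma:=\re\,[\varphi_\sigma(x)e^{iy}],\qquad
v_\sigma:=-\frac{\sigma}{2\,n!}\,\chi(x)\,x^{n-1}\sin2y .
\end{equation*}
Then, on the line $x=0$,
\begin{equation}\label{data}
\begin{gathered}
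Bu_\sigma=0,\qquad Au_\sigma=\cos y,\\
\partial_xBu_\sigma=-2\sigma\cos y,\qquad Bv_\sigma=-\sigma\cos2y .
\end{gathered}
\end{equation}
(For the last equality, note that only the first term of $B$ contributes
when $x=0$.)

Let $\varepsilon>0$ be a small number, to be fixed in Lemma \ref{stripe}.

\begin{defn}
Put $p_\sigma:=\varepsilon u_\sigma+\varepsilon^2v_\sigma$. The {\it stripe of
sign $\sigma$} is the function
\begin{equation*}
W_\sigma(x,y):=\sin x+L^np_\sigma(x,y),\qquad |x|\le\pi/2,\quad y\in\R .
\end{equation*}
\end{defn}

It is $2\pi$-periodic in $y$, and $W_\sigma(\pm\pi/2,y)=\pm1$.

We now lay stripes side by side. Take $\ell\in\Z$. For $j\in\Z$, set
\[
\sigma_j(y):=
\begin{cases}
\sign(\ell y),&\text{if } 1\le j\le|\ell|;\\
1,&\text{otherwise},
\end{cases}
\]
and define
\begin{equation}\label{G}
G_\ell(x,y):=\sin\Bigl(x-\frac{n\pi}2\Bigr)
+\sum_{j\in\Z}(-1)^j\,p_{\sigma_j(y)}(x-j\pi,\,y).
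\end{equation}
The terms of the sum have disjoint supports. Let $K_\ell$ be the segment
$[0,(|\ell|+1)\pi]$ of the real axis if $\ell\ne0$, and let $K_0:=\emptyset$.
Then $G_\ell$ is real and $C^\infty$ on $\C\setminus K_\ell$, and there it is
bounded, as is each of its derivatives. The function $G_0$ is doubly
periodic. By construction,
\begin{equation}\label{LG}
L^nG_\ell(x,y)=(-1)^j\,W_{\sigma_j(y)}(x-j\pi,\,y),\qquad |x-j\pi|\le\pi/2 .
\end{equation}

\subsection{Sturm chains}\label{Chains}
Take a monic complex polynomial $P(t)$, of degree $d\ge1$. We call $P$
{\it reduced} if it has no real root and no pair of conjugate roots.
Writing $P=R_0+iR_1$, with $R_0$, $R_1$ real, this means that $R_0$ and
$R_1$ are coprime. Note that $\deg R_1<\deg R_0=d$.

For a reduced $P$, Euclid's algorithm gives the {\it Sturm chain}
\begin{equation}\label{chain}
R_{j-1}=S_jR_j-R_{j+1},\qquad \deg R_{j+1}<\deg R_j,\qquad 1\le j\le l,
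\end{equation}
in which $R_l$ is a non-zero constant and $R_{l+1}=0$. Each quotient $S_j$
has degree $\ge1$, and these degrees add up to $d$. Let $s_j$ be the leading
coefficient of $S_j$.

Let $d_+$, $d_-$ be the numbers of roots of $P$ in the upper and lower
half-planes. We shall use the classical formula
\begin{equation}\label{routh}
d_--d_+=\sum_{\deg S_j\ \mathrm{odd}}\sign s_j .
\end{equation}
Both sides are equal to the Cauchy index of $R_1/R_0$ on $\R$: the left
side by the argument principle, the right side by Sturm's theorem
(\cite{gantmacher}, Chapter XV).

\begin{defn}
The {\it winding set} of $P$ is
\begin{equation*}
\W(P):=\{\wind(Ph)\mid Ph \text{ has no zero}\}\subset\Z .
\end{equation*}
The {\it $j$-th step set} of a reduced $P$ is
\[
\Sigma_j:=
\begin{cases}
(\sign s_j)\,\N,&\text{if } \deg S_j=1;\\
\Z,&\text{if } \deg S_j\ge2 .
\end{cases}
\]
\end{defn}

\begin{example}\label{ex}
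Take $P=(t-\frac72i)(t-\frac32i)(t+\frac12i)$. Then
\begin{gather*}
R_0=t^3-\tfrac{11}4t,\quad R_1=-\tfrac92t^2-\tfrac{21}8,\quad
R_2=\tfrac{10}3t,\quad R_3=\tfrac{21}8;\\
S_1=-\tfrac29t,\qquad S_2=-\tfrac{27}{20}t,\qquad S_3=\tfrac{80}{63}t .
\end{gather*}
Thus $\Sigma_1=\Sigma_2=-\N$, whereas $\Sigma_3=\N$. This polynomial
belongs to the order $n=3$ and the degree $m=\frac72$; see \eqref{polar}.
\end{example}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\bigskip
\section{The main results.}\label{Results}
\medskip

\noindent{\bf Theorem S. }
{\em
Take $n\ge2$ and $k\in\Z$. There is a real $C^\infty$ function $f$,
defined near $0$, such that $0$ is an isolated zero of $L^nf$ and
$$\ind_n(f)=k .$$}

\begin{cor}
Loewner's conjecture for $C^\infty$ functions is false in every order
$n\ge2$.
\end{cor}

Only the orders $n\ge3$ of this corollary are claimed as new.

\medskip
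We turn to homogeneous functions. By a {\it homogeneous function of degree
$m$} we mean $f(re^{i\theta})=r^mh(\theta)$, where $m$ is a real number. If
$m>n$, then $f$ is of class $C^n$ and $L^nf(0)=0$.

\medskip
\noindent{\bf Theorem W. }
{\em
Let $P$ be reduced.
\begin{itemize}
\item[(i)] If all the roots of $P$ lie in the upper half-plane, then
$\W(P)=-\N$. If they all lie in the lower half-plane, then $\W(P)=\N$.
\item[(ii)] If $P$ has roots in both half-planes, then $\W(P)=\Z$.
\end{itemize}}
\medskip

The sign restriction in (i) goes back to Loewner \cite{loewner}, who also
characterised the convolution operators subject to such a restriction. We
include its short proof. The counterexamples come from (ii).

\medskip
\noindent{\bf Theorem H. }
{\em
Take $n\ge1$, and a real number $m>n$. Consider the homogeneous functions $f$ of
degree $m$ for which $0$ is an isolated zero of $L^nf$.
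\begin{itemize}
\item[(i)] If $m\ge2n-2$, or if $m$ is an integer, then $\ind_n(f)\le n$
for all of them.
\item[(ii)] Otherwise, every integer is the index $\ind_n(f)$ of one of
them, with $h$ a trigonometric polynomial.
\end{itemize}}

\begin{cor}\label{semialg}
Take $n\ge3$ and $k\in\Z$. There is a semialgebraic function $f:\C\to\R$,
of class $C^{2n-3}$, and real analytic outside $0$, such that $0$ is the
only zero of $L^nf$ and $\ind_n(f)=k$.
\end{cor}

Since $2n-3\ge n$, these functions have all the derivatives needed to
state \eqref{loewner}. In particular, for $n\ge3$, the inequality fails for $C^n$
functions definable in any o-minimal expansion of the real field.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\bigskip
\section{Lemmas.}\label{Lemmas}
\medskip

The first three lemmas concern stripes; in them $n\ge2$.

\begin{lem}\label{stripe}
Let $\varepsilon>0$ be small enough. Then $\sigma\im W_\sigma>0$ at every
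point where $\re W_\sigma=0$. Consequently, $|W_\sigma|\ge c$ for some
$c>0$, and along any path from $x=-\pi/2$ to $x=\pi/2$ the argument of $W_\sigma$
increases by $-\sigma\pi$.
\end{lem}

All estimates below are uniform in $y$, by periodicity. We have
\begin{equation*}
\re W_\sigma=\sin x+\varepsilon Au_\sigma+\varepsilon^2Av_\sigma,\qquad
\im W_\sigma=\varepsilon Bu_\sigma+\varepsilon^2Bv_\sigma .
\end{equation*}
Suppose $\re W_\sigma(x,y)=0$, $|x|\le\pi/2$. Then $x=O(\varepsilon)$, and
so, by \eqref{data},
$$x=-\varepsilon\cos y+O(\varepsilon^2).$$
Expanding about $x=0$, and using \eqref{data} again, we find
\begin{equation*}
\begin{split}
\im W_\sigma(x,y)
&=\varepsilon x\cdot(-2\sigma\cos y)-\varepsilon^2\sigma\cos2y+O(\varepsilon^3)\\
&=\sigma\varepsilon^2(2\cos^2y-\cos2y)+O(\varepsilon^3)
=\sigma\varepsilon^2+O(\varepsilon^3).
\end{split}
\end{equation*}
This is the first assertion. Thus $W_\sigma$ omits the closed ray
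$-\sigma i\,[0,\infty)$. Being periodic in $y$, it is bounded away from $0$.
On the complement of that ray there is a continuous branch of the argument,
equal to $\sigma\pi$ at $-1$ and to $0$ at $1$. The lemma is proved.

\medskip
From now on $\varepsilon$ and $c$ are fixed, so as to suit both signs.

\begin{lem}\label{around}
We have $|L^nG_\ell|\ge c$ on $\C\setminus K_\ell$. The winding number of
$L^nG_\ell$ along a large, positively oriented, circle is $\ell$.
\end{lem}

The inequality follows from \eqref{LG}. Replace the circle by a large
rectangle whose vertical sides lie on lines $x\in\frac\pi2+\pi\Z$. On each of these
sides $L^nG_\ell$ is constant. The lower side crosses the $j$-th stripe from
left to right, and the upper side crosses it from right to left. By Lemma
\ref{stripe}, the total increase of the argument is
$$\pi\sum_j\,[\sigma_j(1)-\sigma_j(-1)]=2\pi\ell .$$

\medskip
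Write $w=x+iy$ for the variable of $G_\ell$. For $0<\eta\le1$, put
\begin{equation}\label{F}
E(w):=\exp\bigl[-\eta\,(1+|w|^2)^{1/4}\bigr],\qquad F_\ell:=E\cdot G_\ell .
\end{equation}

\begin{lem}\label{damp}
On $\C\setminus K_\ell$, the function $F_\ell$ and each of its derivatives are
$O(E)$. If $\eta$ is small enough, then $|L^nF_\ell|\ge\frac c2E$ there, and the
winding number of $L^nF_\ell$ along a large circle is $\ell$.
\end{lem}

Every derivative of positive order of $(1+|w|^2)^{1/4}$ is bounded. Hence
$|\partial^\alpha E|\le C_\alpha\eta E$ for $\alpha\ne0$, with $C_\alpha$
independent of $\eta$. The derivatives of $G_\ell$ are bounded, so Leibniz's
rule gives the first assertion, and also
$$|L^nF_\ell-E\cdot L^nG_\ell|\le C\eta E .$$
It remains to take $C\eta\le c/2$, and to apply Lemma \ref{around}.

\medskip
The other two lemmas concern functions on the circle. Let $\alpha$, $\beta$ be
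real $C^1$ functions on the circle, with no common zero, and suppose that the zeros
of $\beta$ are simple. Counting the crossings of the real axis, we have
\begin{equation}\label{count}
\wind(\alpha+i\beta)=\frac12\sum_{\beta(\theta)=0}
\sign\,[\alpha(\theta)\beta'(\theta)] .
\end{equation}

\begin{lem}\label{generic}
Let $Q_0$, $Q_1$ be linearly independent real polynomials. The functions $h$
for which $Q_0h$ and $Q_1h$ have no common zero form an open dense set in the
$C^\infty$ topology.
\end{lem}

Openness is clear. Let $e$ be the larger of the two degrees, and $T$ the
space of real trigonometric polynomials of degree $\le e$. The elements of
$T$ realise every $e$-jet at every point. Hence, for any $h$, the map
$$(\theta,g)\mapsto\bigl(Q_0(h+g)(\theta),\,Q_1(h+g)(\theta)\bigr),\qquad
g\in T,$$
is a submersion into $\R^2$. Its zero set has dimension $\dim T-1$, so the
projection of this set to $T$ has measure zero. This proves density.

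Taking $Q_1=tQ_0$, we see in particular that, for $Q_0\ne0$ and generic $h$, the zeros
of $Q_0h$ are simple.

\medskip
Now take a reduced $P$, with Sturm chain \eqref{chain}. Put
$$P_j:=R_{j-1}+iR_j,\qquad 1\le j\le l+1 .$$
Thus $P_1=P$, while $P_{l+1}$ is a non-zero real constant. The sets
$\W(P_j)$ are defined as for $P$. Clearly $\W(P_{l+1})=\{0\}$.

\begin{lem}\label{climb}
For $1\le j\le l$, we have $\W(P_j)\supset\W(P_{j+1})+\Sigma_j$.
\end{lem}

Proof. Take an element $\tau N$ of $\Sigma_j$, where $N\in\N$ and $\tau=\pm1$;
if $S_j$ is linear, then $\tau=\sign s_j$. The following remark will be used
twice. At a simple zero of a function $\beta$, with the sign of $\beta'$
given in advance, we can choose the jet of $\beta$ in either of two ways:
\begin{itemize}
\item[(a)] so that $|S_j\beta|$ is as small as we wish;
\item[(b)] so that $|S_j\beta|$ is as large as we wish, and
$\sign\,[S_j\beta\cdot\beta']=\tau$.
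\end{itemize}
For (a), take the whole jet small. For (b), take $|\beta'|$ large if $S_j$ is
linear; otherwise adjust the derivative of order $\deg S_j$.

\smallskip
Suppose first that $j=l$. Then $R_l$ is a constant, $\beta:=R_lh$ is an
arbitrary function, and $P_lh=S_l\beta+i\beta$. Choose $\beta$ with exactly
$2N$ zeros, all simple and of type (b). By \eqref{count},
$\wind(P_lh)=\tau N$.

\smallskip
Suppose now that $j<l$. Put $e:=\deg R_j$, so that $0\le\deg R_{j+1}<e$. Take
$h$ such that $P_{j+1}h$ has no zero, and write
$$\beta:=R_jh,\qquad\gamma:=R_{j+1}h,\qquad k:=\wind(\beta+i\gamma).$$
We must realise $k+\tau N$ by $P_j$.

{\it Step 1. We may assume that $\beta$ has zeros, all of them simple.}
After a small perturbation of $h$ we have $\gamma\not\equiv0$. Take a
bump function $\rho\not\equiv0$ on whose support $\gamma$ has no zero, and
add to $h$ the function
$$s\,\lambda^{\frac12-e}\rho(\theta)\cos\lambda\theta,\qquad 0\le s\le1,$$
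where $\lambda$ is a large integer. This changes $\gamma$ by
$O(\lambda^{-1/2})$, so $\gamma$ still has no zero on the support of $\rho$.
Nothing changes off that support. Hence $k$ is preserved. For $s=1$, the
function $\beta$ acquires an oscillating term whose amplitude is of order
$\lambda^{1/2}$, so it changes sign. By Lemma \ref{generic}, one more small
perturbation makes its zeros simple.

Let these zeros be $\theta_1,\dots,\theta_q$. Since
$-\gamma+i\beta=i(\beta+i\gamma)$, formula \eqref{count} gives
\begin{equation}\label{k}
2k=\sum_{\nu=1}^q\sign\,[-\gamma(\theta_\nu)\beta'(\theta_\nu)] .
\end{equation}

{\it Step 2. We alter $\beta$ near its zeros.}
Fix $\kappa>0$ such that $|\gamma(\theta_\nu)|>2\kappa$ for all $\nu$, and
put $M:=\max|\gamma|+\kappa$. Fix also a closed arc $J$, of positive length, on which
$\beta$ has no zero. Let $I_\nu$ be the arc of radius $\delta$ about
$\theta_\nu$. For $\delta$ small, these arcs and $J$ are pairwise disjoint, and
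$|\gamma|>2\kappa$ on each $I_\nu$.

Choose a $C^\infty$ function $\tilde\beta$, equal to $\beta$ off the arcs
$I_\nu$ and near their ends, with the following properties.
\begin{itemize}
\item[(1)] It has exactly $2N+1$ zeros in $I_1$, and exactly one in each other
$I_\nu$. All of them are simple.
\item[(2)] At $N$ of the zeros in $I_1$, which we call {\it marked},
$$\sign\,[-\gamma\tilde\beta']=-\tau,\qquad
\sign\,[S_j\tilde\beta\cdot\tilde\beta']=\tau,\qquad|S_j\tilde\beta|>M .$$
\item[(3)] At all its other zeros, $|S_j\tilde\beta|<\kappa$.
\item[(4)] On each $I_\nu$ we have $|\tilde\beta|\le2\max_{I_\nu}|\beta|$.
\end{itemize}
This is possible. The sign of $\tilde\beta'$ alternates along the zeros in $I_1$, so at least
$N$ of them satisfy the first condition of (2). We prescribe the jets at the zeros by (a)
and (b). Each jet is then used only on a neighbourhood of its zero, so
small that the Taylor polynomial has no other zero there and satisfies (4).
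These pieces are joined by small functions of the appropriate signs.
By (4), $\max|\tilde\beta-\beta|\to0$ as $\delta\to0$.

{\it Step 3. We solve $R_j\tilde h=\tilde\beta$.}
By Fourier series, $R_jg=\psi$ is solvable on the circle if and only if
$\psi$ is orthogonal to the space $V$ of real trigonometric
polynomials whose frequencies $\mu\in\Z$ satisfy $R_j(i\mu)=0$. For such
$\psi$, real and smooth, there is a real smooth solution with
\begin{equation}\label{inverse}
\|g\|_{C^{e-1}}\le C\|g\|_{H^e}\le C'\max|\psi| .
\end{equation}
The space $V$ is finite dimensional, and no non-zero element of $V$ vanishes on $J$.
Hence we can make $\tilde\beta-\beta$ orthogonal to $V$ by adding to
$\tilde\beta$ a linear combination of finitely many fixed functions supported
in $J$. Its coefficients tend to $0$ with $\delta$. For $\delta$ small this
creates no new zero, so (1), (2) and (3) remain true. By \eqref{inverse} there is
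an $\tilde h$ such that $R_j\tilde h=\tilde\beta$, and such that
$\tilde\gamma:=R_{j+1}\tilde h$ satisfies $|\tilde\gamma-\gamma|<\kappa$
everywhere.

{\it Step 4. We count.}
By \eqref{chain}, $P_j\tilde h=\tilde\alpha+i\tilde\beta$, where
$\tilde\alpha=S_j\tilde\beta-\tilde\gamma$. On the arcs $I_\nu$ we have
$\kappa<|\tilde\gamma|<M$, and $\tilde\gamma$ has the sign of $\gamma$. Hence
$\tilde\alpha$ has the sign of $-\gamma$ at each unmarked zero of $\tilde\beta$, and
the sign of $S_j\tilde\beta$ at each marked one. In particular $P_j\tilde h$
has no zero.

The sum of $\sign\,[-\gamma\tilde\beta']$ over all the zeros of $\tilde\beta$
is $2k$, by \eqref{k}, because the additional zeros in $I_1$ cancel in pairs.
When $-\gamma$ is replaced by $\tilde\alpha$, each of the $N$ marked terms changes
from $-\tau$ to $\tau$, and the other terms do not change. By \eqref{count},
$\wind(P_j\tilde h)=k+\tau N$. Lemma \ref{climb} is proved.

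%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\bigskip
\section{Proofs.}\label{Proofs}
\medskip

Theorems S and H both use the Euler operator
$\vartheta_z:=\bar z\,\partial/\partial\bar z$, through the identity
\begin{equation}\label{euler}
\bar z^{\,n}L^n=2^n\prod_{j=0}^{n-1}(\vartheta_z-j).
\end{equation}

\medskip
We begin with Theorem S. Take $\ell:=2n-k$, and $\eta$ as in Lemma \ref{damp}.
For small $z$, define
\begin{equation*}
f(z):=|z|^{2n-2}F_\ell(1/z),\qquad f(0):=0 .
\end{equation*}
By Lemma \ref{damp}, each derivative of $f$ at $z\ne0$ is bounded by a constant times a power
of $|z|^{-1}$ times $\exp(-\eta|z|^{-1/2})$. Hence $f$ is $C^\infty$, and is
flat at $0$. In particular $L^nf(0)=0$.

Put $w=1/z$. Then $\vartheta_z=-\vartheta_w$, and
$\vartheta_z|z|^{2n-2}=(n-1)|z|^{2n-2}$. Therefore
\begin{equation*}
\begin{split}
\prod_{j=0}^{n-1}(\vartheta_z-j)\,f
&=|z|^{2n-2}\prod_{j=0}^{n-1}(n-1-j-\vartheta_w)\,F_\ell\\
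&=(-1)^n|z|^{2n-2}\prod_{j=0}^{n-1}(\vartheta_w-j)\,F_\ell .
\end{split}
\end{equation*}
By \eqref{euler}, this is the classical identity of Bol:
\begin{equation}\label{bol}
(L^nf)(z)=(-1)^n\,|z|^{2n-2}\,\bar z^{\,-2n}\,(L^nF_\ell)(1/z).
\end{equation}
By Lemma \ref{damp}, the right side does not vanish for small $z\ne0$. As $z$
goes once round a small circle, $\bar z^{\,-2n}$ winds $2n$ times, while $1/z$
describes a large circle in the negative sense. Hence
$\ind_n(f)=2n-\ell=k$. Theorem S is proved.

\medskip
Next we prove Theorem W. Applying Lemma \ref{climb} for $j=l,\dots,1$, we obtain
\begin{equation}\label{sum}
\W(P)\supset\Sigma_1+\cdots+\Sigma_l .
\end{equation}
The degrees of the $S_j$ add up to $d$. Hence, by \eqref{routh}, all the roots of $P$
lie in the upper (resp.\ lower) half-plane if and only if every $S_j$ is
linear with $s_j<0$ (resp.\ $s_j>0$).

If $P$ has roots in both half-planes, then either some $S_j$ has degree
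$\ge2$, or two linear quotients have leading coefficients of opposite signs. In either
case the right side of \eqref{sum} is $\Z$. This gives (ii).

Suppose all the roots lie in the upper half-plane. Then $\W(P)\supset-\N$ by
\eqref{sum}. Conversely, take $h$ such that $Ph$ has no zero. By Lemma
\ref{generic} we may assume, without changing $\wind(Ph)$, that for $1\le j\le l$
the function $P_jh$ has no zero, and the zeros of $R_jh$ are simple. At a zero of
$\beta:=R_jh$, \eqref{chain} gives
$$R_{j-1}h\cdot\beta'=s_j\beta'^{\,2}-R_{j+1}h\cdot\beta'<-R_{j+1}h\cdot\beta' .$$
By \eqref{count}, $\wind(P_jh)\le\wind(iP_{j+1}h)=\wind(P_{j+1}h)$ for $j<l$, and
$\wind(P_lh)\le0$. Hence $\wind(Ph)\le0$. The case of the lower half-plane
follows by complex conjugation. Theorem W is proved.

\medskip
We come to Theorem H. In polar coordinates,
$2\vartheta_z=r\partial_r+i\partial_\theta$. For $f=r^mh(\theta)$,
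\eqref{euler} becomes
\begin{equation}\label{polar}
\bar z^{\,n}L^nf=i^n\,r^m\,Ph,\qquad
P(t):=\prod_{j=0}^{n-1}(t-i\mu_j),\quad \mu_j:=m-2j .
\end{equation}
Thus $0$ is an isolated zero of $L^nf$ if and only if $Ph$ has no zero, and then
\begin{equation}\label{index}
\ind_n(f)=n+\wind(Ph).
\end{equation}

Suppose $m$ is not an integer, and $m<2n-2$. Then
$\mu_j+\mu_{j'}=2(m-j-j')\ne0$ for all $j,j'$, so $P$ is reduced. Moreover
$\mu_0>0>\mu_{n-1}$. By Theorem W, $\wind(Ph)$ can be any integer. It does not change
if $h$ is replaced by a trigonometric polynomial close to it in the $C^n$
norm. This proves (ii).

For (i), we claim that $P=P_+R$, where $R$ is real, and $P_+$ is monic,
non-constant, and has all its roots in the upper half-plane. If $m\ge2n-2$, no
$\mu_j$ is negative, and $R$ is $1$ or $t$. Let $m$ be an integer, and suppose
$\mu_j<0$. Then $j':=m-j$ satisfies $0<j'<j$, and $\mu_{j'}=-\mu_j$. The two
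corresponding factors have the real product $t^2+\mu_j^2$. We put all such
pairs into $R$, together with the factor $t$ if it occurs. The factor $t-im$ is
left in $P_+$, and the claim follows. Now $Rh$ is a real function, so
Theorem W gives
$$\wind(Ph)=\wind\bigl(P_+(Rh)\bigr)\le0 .$$
By \eqref{index}, Theorem H is proved.

\medskip
For Corollary \ref{semialg}, take $m=2n-\frac52$. Since $n\ge3$, we have
$n<m<2n-2$. Take $f=r^mh(\theta)$ as in Theorem H (ii). As $h$ is a
polynomial in $x/r$ and $y/r$, and $m$ is rational, $f$ is semialgebraic, and
is analytic outside $0$. Its derivatives of order $\le2n-3$ are homogeneous of
positive degree, so $f$ is of class $C^{2n-3}$. By \eqref{polar}, $L^nf$ has no
zero other than $0$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\bigskip
\section{What Theorems S and H Leave Open}\label{Open}
\medskip

Neither theorem gives an analytic counterexample, and we prove nothing about
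general analytic functions. The functions of Theorem S are flat at the origin.
Those of Theorem H (ii) have non-integral degree, and by part (i) this cannot be
avoided.

Theorem H shows that the class $C^{2n-3}$ in Corollary \ref{semialg} is the best
possible \emph{for homogeneous functions}: a non-zero homogeneous function of
non-integral degree $m<2n-2$ is not of class $C^{2n-2}$. It gives no bound for
other semialgebraic functions. We do not know whether \eqref{loewner} holds for
every semialgebraic function of class $C^{2n-2}$. Any proof for $n\ge 3$ would have to use more
derivatives than the $n$ which appear in the statement.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\bigskip
\section{Quadratic points of ovaloids.}\label{Quadratic}
\medskip

An {\it ovaloid} is a closed surface in $\R^3$ with positive Gaussian
curvature. A point of a surface is {\it quadratic} if some quadric, smooth at
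that point, has there the same $3$-jet as the surface. This notion is
projectively invariant. It plays the part of the umbilics in projective
geometry; see \cite{ot}, \cite{cg}.

Craizer and Garcia \cite{cg} showed that a generic ovaloid has at least six
quadratic points. Using Loewner's bound of order $3$, they also showed that there
are at least two when the cubic form of the surface is semi-homogeneous at its zeros. Some
such hypothesis is necessary.

\medskip
\noindent{\bf Theorem Q. }
{\em
There are $C^\infty$ ovaloids with exactly one quadratic point. They can be
taken arbitrarily close to the unit sphere in the $C^\infty$ topology.}
\medskip

First observe that if a point of a graph $Z=\Phi(x,y)$ is quadratic, then at that
point the cubic form $d^3\Phi$ is divisible by the quadratic form $d^2\Phi$.
Indeed, after translating and subtracting an affine function from $\Phi$, we
may assume that the point is the origin and the tangent plane is $Z=0$. The
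quadric then has an equation
$$Z=q(x,y)+Z\,\lambda(x,y)+c_0Z^2,$$
with $q$ quadratic and $\lambda$ linear. Its $3$-jet is $Z=q+q\lambda$.

Now take $n=3$, and let $F:=F_0$ be the function of Lemma \ref{damp}. It is
defined on the whole plane. For small $s\ne0$, put
$$\Phi_s:=x^2+y^2+sF .$$
The second derivatives of $F$ are bounded. Hence, at each point,
$d^2\Phi_s$ vanishes on a complex vector $(1,\zeta)$ with $\zeta=i+O(s)$,
uniformly on the plane. The value of $d^3\Phi_s=s\,d^3F$ on this vector is
$$s\,[\,L^3F+O(s)\,E\,],$$
because the third derivatives of $F$ are $O(E)$. Since $|L^3F|\ge\frac c2E$, this
value is nowhere zero if $s$ is small. So the graph of $\Phi_s$ has no
quadratic point.

Apply the projective transformation
$(x,y,Z)\mapsto(2x,2y,Z-1)/(Z+1)$. The graph becomes the surface parametrised by
$$X_s(w):=\frac{(2x,\;2y,\;\Phi_s-1)}{\Phi_s+1},\qquad w=x+iy .$$
The map $X_0$ is the inverse stereographic projection onto the unit sphere.
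Every derivative of $X_s-X_0$ is bounded by a constant times $|s|E$ times a power of
$1+|w|$. Hence, in the chart $1/w$, the difference $X_s-X_0$ extends to a
$C^\infty$ map which is flat at $w=\infty$; and $X_s\to X_0$ in the $C^\infty$
topology on the Riemann sphere, as $s\to0$.

For small $s\ne0$, therefore, $X_s$ is an embedding whose image is an ovaloid. The point
$X_s(\infty)$ is quadratic, since the ovaloid has contact of infinite order there
with the unit sphere. No other point is quadratic. Theorem Q is proved.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\bigskip
\section{Discussions}
\medskip

\subsection{Why the second order is needed}
Every term of $B$ contains the factor $\partial_y$. So if $p$ is periodic
in $y$, then $Bp$ has mean zero on the line $x=0$, and cannot keep one sign there.
In Lemma \ref{stripe} the term $\varepsilon u_\sigma$ does two things: it bends
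the zero set of the real part into the curve $x\approx-\varepsilon\cos y$, and
it gives the imaginary part the slope $-2\sigma\varepsilon\cos y$ across that
curve. The product of these two quantities has non-zero mean. The term
$\varepsilon^2v_\sigma$ merely cancels the oscillating part of the product.

\subsection{The sphere}
By \eqref{bol}, $L^n$ is defined globally on the Riemann sphere, if real
functions are glued by the rule $f(z)=|z|^{2n-2}F(1/z)$. When its zeros are
isolated, their indices add up to $2n$. Thus \eqref{loewner} would force at least
two zeros; for $n=2$ this is Carath\'eodory's conjecture. The function $F_0$
shows that one zero can occur, in every order $n\ge2$.

\subsection{Order two}
The proof of Theorem H (ii) uses $m>n$ only to ensure that $f$ is of class
$C^n$ and that $L^nf(0)=0$. Take $n=2$ and $1<m<2$. The same proof gives homogeneous $C^1$
functions, analytic outside $0$, whose trace-free Hessian has no zero in
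$\C\setminus\{0\}$ and has any prescribed winding number. This is the phenomenon
found in \cite{afu}. In order two it stops just short of the class $C^2$. From
order three onwards it reaches the class $C^n$.

\begin{thebibliography}{99}

\bibitem{alpoge} L.~Alp\"oge, announcement of a counterexample to the $C^\infty$
Carath\'eodory and Loewner conjectures on umbilics, 2026. (Quoted from memory; no
statement of it is used in our proofs.)

\bibitem{ando} N.~Ando, \emph{A conjecture in relation to Loewner's conjecture},
J. Math. Soc. Japan \textbf{57} (2005), 1--20.

\bibitem{afu} N.~Ando, T.~Fujiyama and M.~Umehara, \emph{$C^1$-umbilics with
arbitrarily high indices}, Pacific J. Math. \textbf{288} (2017), 1--26.

\bibitem{cg} M.~Craizer and R.~A.~Garcia, \emph{Quadratic points of surfaces in
projective 3-space}, Quart. J. Math. \textbf{70} (2019), 1105--1134.

\bibitem{gantmacher} F.~R.~Gantmacher, \emph{The Theory of Matrices}, Vol.~2,
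Chelsea, New York, 1959.

\bibitem{hamburger} H.~Hamburger, \emph{Beweis einer Carath\'eodoryschen
Vermutung}, I, Ann. of Math. \textbf{41} (1940), 63--86; II and III, Acta Math.
\textbf{73} (1941), 175--332.

\bibitem{ivanov} V.~V.~Ivanov, \emph{The analytic Carath\'eodory conjecture},
Siberian Math. J. \textbf{43} (2002), 251--322.

\bibitem{loewner} C.~Loewner, \emph{A topological characterization of a class of
integral operators}, Ann. of Math. \textbf{49} (1948), 316--332.

\bibitem{ot} V.~Ovsienko and S.~Tabachnikov, \emph{Hyperbolic Carath\'eodory
conjecture}, Proc. Steklov Inst. Math. \textbf{258} (2007), 178--193.

\bibitem{titus} C.~J.~Titus, \emph{A proof of a conjecture of Loewner and of the
conjecture of Carath\'eodory on umbilic points}, Acta Math. \textbf{131} (1973),
43--77.

\end{thebibliography}

\end{document}
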